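\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathcal{H}^{n-1}}
\def\eps{\varepsilon}
\def\MA{Monge-Amp\`ere }
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\title[Rectifiability of the singular set]{Rectifiability of the singular set of optimal transport onto non-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In all dimensions, we prove that the singular set of an optimal transport map agrees with its set of discontinuities up to an $\HH$-null set, and hence is countably $(n-1)$-rectifiable. The densities are continuous and positive, and the target is any bounded domain whose boundary is real-analytic or, more generally, smooth of finite type. The main tools are an estimate on the eccentricity of sections at flat boundary points and a maximal inequality for sections of arbitrary convex functions.
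\end{abstract}

\maketitle

\section{Introduction}
Let $f$ and $g$ be probability densities on bounded open sets $U_1$ and $U_2$ in $\R^n$, $n\ge2$. The optimal transport is the map $T$ which pushes $f$ forward to $g$ with the least cost
$$\int_{U_1}|Tx-x|^2f(x)\,dx.$$
By Brenier \cite{B}, $T=\nabla u$ for a convex function $u:\R^n\to\R$. Caffarelli \cite{C2} showed that for smooth positive densities $T$ is smooth when $U_2$ is convex, and that it can be discontinuous otherwise.

For a general target there are two sets to consider. One is the set $J\subset U_1$ where $u$ is not differentiable. As for any convex function, it is covered by countably many Lipschitz hypersurfaces \cite{Z}. The other is the \emph{singular set} $\Sigma\supset J$, the relatively closed set of points of $U_1$ having no neighborhood that $T$ maps homeomorphically onto an open subset of $U_2$. Away from $\Sigma$ the interior theory of the \MA equation applies. Figalli \cite{F} in the plane and Figalli-Kim \cite{FK} in all dimensions proved that $|\Sigma|=0$, see also \cite{DF2}, \cite{GO}. De Philippis and Figalli \cite{DF1} asked for finer estimates on its size, and it is conjectured that $\Sigma$ is $(n-1)$-rectifiable, like $J$ (see \cite[Section 4]{G}).

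In the plane, Yu \cite{Y} and Figalli \cite{F} described the discontinuities as $C^1$ curves away from a countable set. Precise descriptions are also known for special targets, such as separated convex pieces (Kitagawa-McCann \cite{KM}, Chen-Liu \cite{CL}), and polygons or polyhedra (see McCann-Rakshit \cite{MR} and the references in \cite{CLLLW}). For general smooth data, Chen-Li-Li-Liu-Wu \cite{CLLLW} very recently proved that $\Sigma$ has Hausdorff dimension at most $n-1$. This leaves open whether $\Sigma$ is rectifiable, and even whether $\HH$ is $\sigma$-finite on it.

In this work we prove the conjecture for all real-analytic targets and for generic smooth ones. We say that $U_2$ has \emph{finite type} if it has $C^\infty$ boundary, no line has contact of infinite order with $\partial U_2$, and the Gauss curvature of $\partial U_2$ does not vanish to infinite order at any point.

\begin{thm}\label{main}
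Let $U_1,U_2\subset\R^n$ be bounded open sets, and let $f$, $g$ be probability densities that are continuous and positive on $\overline U_1$, $\overline U_2$. If $U_2$ has finite type, then
$$\HH(\Sigma\setminus J)=0.$$
In particular, $\Sigma$ is covered by countably many Lipschitz hypersurfaces up to an $\HH$-null set, and $T\in SBV_{loc}(U_1)$.
\end{thm}

A compact analytic hypersurface contains no line, and each of its components has a point of non-zero Gauss curvature. Thus analytic domains have finite type, and domains of finite type are open and dense among smooth domains. Nothing is assumed about $\partial U_1$. We do not treat smooth targets that degenerate to infinite order, and we do not claim that $\HH(\Sigma)$ is finite.

The difficulty lies in the points $x$ where $u$ is differentiable and $\nabla u(x)\in\partial U_2$. No jump is visible there, and the sections can be very eccentric. Moreover, without convexity the \MA measure need not be doubling near $\partial U_2$, so the boundary theory of \cite{C3} is not available.

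Our starting point is an idea of Savin and Yu \cite{SY}, who controlled the growth of eccentricity between planar convex domains by working in a compact family of affinely normalized solutions. We use their scheme to show that if $\partial U_2$ looks flat in one small section, then it looks flat in all smaller ones. This turns out to be incompatible with the differentiability of $u$ at $x$. On the other hand, as in \cite{SY}, the boundary straightens after normalization if the long axis of the sections keeps crossing it transversally. We deduce that at almost every point in question the long axis is tangent to $\partial U_2$ along a sequence of heights. At those heights the size of $\Sigma\setminus J$ is controlled by the area of $\partial U_2$, with no loss. We can then blow up at a point of density, and the limit is rigid enough to be ruled out by direct computation.

We borrow several other tools. The limits in the flat case are classified with the monotonicity formula of Collins-Tong \cite{CT}. The use of the \MA measure of $u+|x|^2/2$ is due to Mooney \cite{Mo}. Coverings by Macbeath regions go back to \cite{Ma}, \cite{BL}. They were brought to this problem in \cite{CLLLW}, together with the covering cost of a section, polynomial limits of the boundary, and weights that are negative powers of the distance to $\partial U_2$.

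The paper is organized in the following way. Section 2 contains the covering lemmas and introduces the normalized solutions. In Section 3 we estimate the eccentricity and rule out flat sections. Tangential sections are found in Section 4, and Section 5 concludes the proof of Theorem \ref{main}.

\section{Sections, coverings and normalized solutions}
We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of the height of the sections, and $a\sim b$ if $a\lesssim b\lesssim a$. The same notation is used for inclusions of symmetric convex sets up to dilation. The polar of a set $Z$ is denoted by $Z^\circ$.

\begin{defi}
Let $w:\R^n\to\R\cup\{+\infty\}$ be convex and lower semicontinuous, with Legendre transform $w^*$, and let $\partial w(y)\ne\emptyset$. The \emph{symmetric section} and the \emph{dual section} of height $h$ at $y$ are
\begin{align*}
K_h(y)&=\{z\,|\,w(y+z)+w(y-z)-2w(y)\le h\},\\
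S_h(y)&=\{x\,|\,w^*(x)+w(y)-x\cdot y\le h\}.
\end{align*}
We call $Q_h(y)=y+\frac1{100}K_h(y)$ a \emph{cell}.
\end{defi}

\begin{lem}\label{basic}
Write $K=K_h(y)$ and $S=S_h(y)$.
\begin{enumerate}
\item $tK\subset K_{th}(y)\subset K$ for $0<t\le1$, and $\frac h2(S-S)^\circ\subset K\subset3h(S-S)^\circ$.
\end{enumerate}
If $K$ is bounded with non-empty interior, then $|S||K|\sim h^n$ and the following hold.
\begin{enumerate}
\item[(2)] $\partial w(y+\frac12K)\subset S$ and $\partial w^*(S')\subset y+CK$, where $S'$ is the dilation of $S$ by $\frac12$ about its center of mass.
\item[(3)] If $y'\in y+\frac18K$, then $\frac14K\subset K_h(y')\subset4K$. If $\theta\le\frac18$, $h'\le2h$ and $y'+\theta K_{h'}(y')$ meets $y+\theta K$, then $y'\in y+33\theta K$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $y=0$ and $w\ge0=w(0)$, so that $w^*\ge0=w^*(0)$, $S=\{w^*\le h\}$, and $w\le h$ on $K$.

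The first part of (1) is convexity. For $x,x'\in S$ we have $w(z)+w(-z)\ge z\cdot(x-x')-2h$. Conversely, if $|z\cdot x|\le h/2$ on $S$, then $|z\cdot x|\le\frac12\max\{h,w^*(x)\}$ for all $x$, hence $w(\pm z)\le h/2$. This gives (1), and the volume relation follows by John's lemma.

If $z\in\frac12K$ and $x\in\partial w(z)$, then $w^*(x)\le x\cdot z\le w(2z)\le h$. If $x\in S'$, then $x+c(S-S)\subset S$, hence $\partial w^*(x)\subset Ch(S-S)^\circ$. This gives (2).

If $y'\in\frac12K$, then $\frac12K\subset K_{2h}(y')\subset2K_h(y')$. For $y'\in\frac18K$ we can exchange the roles of $y$ and $y'$. For the last claim, comparison through a common point gives $K_{h'}(y')\subset32K$.
\end{proof}

The following maximal inequality replaces the doubling property. The proof uses an obstacle problem for the \MA equation, compare \cite{S}.

\begin{lem}\label{weak}
Let $\Phi$ be convex and $L$-Lipschitz on $\R^k$, with symmetric sections $K^\Phi_h$, and let $\Lambda(s)=\sup_{h>0}h^{k/2}/|K^\Phi_h(s)|$. Then $|\{\Lambda>\lambda\}|\le C(k)L^k\lambda^{-2}$.
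\end{lem}

\begin{proof}
Consider the $L$-Lipschitz convex functions $\Psi\ge\Phi$ with $\det D^2\Psi\le\lambda^2$ in the Alexandrov sense. An example is $\Phi(0)+L(|s|^2+R^2)^{1/2}$ with $R$ large. The \MA measure of a convex envelope lives on the contact set, so this class is closed under taking the convex envelope of the minimum of two members. It is also closed under decreasing limits, hence it has a least element $\Psi$.

We claim that $\det D^2\Psi=\lambda^2$ in $\{\Psi>\Phi\}$. In a tiny ball in this set, replace $\Psi$ by the solution of $\det D^2\Psi'=\lambda^2$ with the same boundary values. Then $\Phi<\Psi'\le\Psi$, and the convex envelope of the modified function is in the class. By minimality $\Psi'=\Psi$.

Thus $\lambda^2|\{\Psi>\Phi\}|\le|B_L|$. Where $\Psi=\Phi$ we have $K^\Phi_h\supset K^\Psi_h$. Either $|K^\Psi_h|=\infty$, or Lemma \ref{basic} gives $h^k/|K^\Psi_h|\sim|S^\Psi_h|\lesssim\lambda^2|K_h^\Psi|$. So $\Lambda\le C\lambda$ at these points.
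\end{proof}

We apply this as follows. Let $w$ be convex and Lipschitz on $\R^n$ and let $\psi$ be a $C^2$ map from a cube in $\R^k$ to $\R^n$, extended to a larger ball. For $C$ large, $\Phi=w\circ\psi+C|s|^2$ is convex there, and its second difference at $s$ with increment $\xi$ exceeds that of $w$ at $\psi(s)$ with increment $D\psi(s)\xi$ by at least $|\xi|^2$. We extend $\Phi$ to a Lipschitz convex function on $\R^k$. For $s$ in the cube and $t$ small,
\begin{equation}\label{pull}
\xi\in K^\Phi_t(s)\quad\Longrightarrow\quad|\xi|\le\sqrt t,\quad D\psi(s)\xi\in K_t(\psi(s)).
\end{equation}

\begin{lem}\label{cover}
For $t$ small, any set $Z$ in the $t^2$-neighborhood of the image of the cube is covered by $Ct^{-k/2}$ sets $Q_t(y)\cap B_{\sqrt t}(y)$ with $y\in Z$. The constants depend only on the cube, the Lipschitz constant of $w$ and the $C^2$ norm of $\psi$.
\end{lem}

\begin{proof}
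For $y\in Z$ pick $s(y)$ with $|y-\psi(s(y))|\le t^2$. Fix $\theta$ small and choose a maximal disjoint family of sets $s_i+\theta K^\Phi_t(s_i)$ with $s_i=s(y_i)$. By Lemma \ref{basic}(3) the integral of $\Lambda$ over each of them is $\gtrsim t^{k/2}$. Since $\Lambda$ is locally integrable, there are at most $Ct^{-k/2}$ of them. Every $s(y)$ lies in some $s_i+33\theta K_t^\Phi(s_i)$, and then by \eqref{pull}
$$|y-y_i|\le C\theta\sqrt t+2t^2,\qquad y-y_i\in33\theta K_t(\psi(s_i))+B_{C\theta^2t+2t^2}.$$
All sections $K_t$ contain $B_{ct}$, and the conclusion follows. The case $k=0$ is trivial.
\end{proof}

We return to the transport problem. Set $u=+\infty$ outside a large closed ball, so that $v=u^*$ is Lipschitz on $\R^n$. Unless stated otherwise, sections are those of $v$. Where $v$ is differentiable, let
$$v_y(p)=v(y+p)-v(y)-\nabla v(y)\cdot p.$$

Given $K=K_h(y)$, let $D_1e_1$ be a longest vector in $K$, with $|e_1|=1$. Let $D_2\ge\dots\ge D_n$ and $e_2,\dots,e_n$ be the lengths and directions of the axes of the John ellipsoid of $K\cap e_1^\perp$. Then $D_n\gtrsim h$, and $K\sim AB_1$ for $Az=\sum D_iz_ie_i$. We call $z=(z_1,z')$ the \emph{normalized coordinates} of the point $y+Az$. In these coordinates $|z_1|\le1$ on $K$, and the cell contains a ball $B_{c_0}$ with $c_0=c_0(n)$. The \emph{normalized solution} is the pair
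$$\tilde v(z)=\frac1hv_y(Az),\qquad\tilde u=\tilde v^*.$$
By Lemma \ref{basic}, $S_h(y)$ is comparable to a box with sides $h/D_i$. We write
$$D=D(y,h)=D_1,\qquad W=W(y,h)=Dh^{\frac{n-2}2},\qquad M=\partial U_2.$$

\begin{prop}\label{setup}
Suppose $\HH(\Sigma\setminus J)>0$. Then there are a compact set $E\subset M$, a finite measure $\mu\ne0$ on $E$ and an integer $m\ge2$ with the following properties.
\begin{enumerate}
\item For $y\in E$ we have $\partial v(y)=\{x\}$ with $x\in U_1$ and $\partial u(x)=\{y\}$. The diameters of $K_h(y)$ and $S_h(y)$ tend to $0$ with $h$, uniformly on $E$.
\item $\mu(\{\nabla v\in B\})\lesssim r^{n-1}$ for every ball $B$ of radius $r$.
\item Near $E$ we have $U_2=\{H>0\}$, where $H(y)=y_n-q(y_1,\dots,y_{n-1})$, $\det D^2q\neq0$, and $\max_{1\le k\le m}|\partial_e^kH|\ge c$ for all unit vectors $e$.
\item For $y\in E$ and $h$ small, $D_1D_2^2\lesssim h$. Also, $|p\wedge p'|\lesssim\sqrt h$ whenever $v_y(p)\le h$ and $v_y(p')\le h$.
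\end{enumerate}
Moreover, (1) and (2) imply that for $y\in E$ and $h$ small
\begin{equation}\label{vol}
|S_h(y)|\lesssim h^{n/2}\lesssim|K_h(y)|,\qquad\mu\big(y+\tfrac12K_h(y)\big)\lesssim|S_h(y)|\frac Dh\lesssim W.
\end{equation}
\end{prop}

\begin{proof}
We have $\det D^2u\ge c$ in $U_1$ in the Alexandrov sense. By \cite[Theorem 1.1]{Mo}, at $\HH$-almost every point such a function has a supporting plane touching only at that point. Hence for $\HH$-almost every $x\in\Sigma\setminus J$ we have $\partial u(x)=\{y\}$ and $\partial v(y)=\{x\}$, with $y\in\overline U_2$. If $y\in U_2$, then near $x$ the \MA measure of $u$ is comparable to Lebesgue measure and small sections are compact. By Caffarelli's theory $u$ is then $C^1$ and strictly convex near $x$ (see \cite{C2}, \cite{FK}), which contradicts $x\in\Sigma$. So $y\in M$.

Frostman's lemma \cite[Theorem 8.8]{Mat} gives a non-zero measure on a compact set of such points $x$, with mass at most $r^{n-1}$ in balls of radius $r$. Pushing it forward by $\nabla u$ we obtain $E$ and $\mu$ satisfying (1) and (2). The uniformity in (1) is by compactness.

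For $h$ small $S_h\subset U_1$. Lemma \ref{basic}(2) and the transport condition give $|S_h|\lesssim|K_h|$, hence the first part of \eqref{vol}. The second follows by covering $S_h$ with balls of radius $h/D$.

The Gauss curvature vanishes only to finite order, so each of its zeros lies on the regular part of the zero set of one of its derivatives. Thus the zeros are covered by countably many smooth images of $[0,1]^{n-2}$. By Lemma \ref{cover} and \eqref{vol}, each has $\mu$-measure at most $C\sup_ED(\cdot,h)$, which tends to $0$. Restricting $E$, we obtain (3).

Let $\hat u=u+|x|^2/2$. Its \MA measure is locally finite in $U_1$, so $\limsup_{r\to0}r^{1-n}|\partial\hat u(B_r(x))|<\infty$ for $\HH$-almost every $x$. Restricting $E$, we may assume $|\partial\hat u(B_r(x))|\le Cr^{n-1}$ for $x\in\nabla v(E)$ and $r\le r_0$. Translate so that $x=y=0$ and $u(0)=0$, and let $\pi$ be a $2$-plane through $0$. Each subgradient of $\hat u|_\pi$ is the projection of one of $\hat u$, and $\partial\hat u(B_{2r})$ contains the $r$-neighborhood of $\partial\hat u(B_r)$. Hence the subgradient image of $B_r\cap\pi$ under $\hat u|_\pi$ has area $\lesssim r$. If $Z=\{\hat u\le h\}\cap\pi$ lies in $B_r$, this image contains the interior of $hZ^\circ$, the polar being taken in $\pi$. So $hZ^\circ$ has area $\lesssim r$.

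For $\pi$ spanned by $e_1,e_2$, the set $Z\subset S_h$ lies in a rectangle with sides $Ch/D_1$ and $Ch/D_2$, and we get $D_1D_2\lesssim h/D_2$. For $\pi$ containing $p,p'$, we use that $Z\subset B_{2\sqrt h}$ and that $p\cdot x\le u(x)+v(p)\le2h$ on $Z$, and likewise for $p'$. This proves (4).
\end{proof}

\emph{For the rest of the paper we fix $E$ and $\mu$ as in Proposition \ref{setup}, and we seek a contradiction.}

Let $H_k$ be the term of degree $k$ in the Taylor expansion of $H$ at $y\in E$, and with $K=K_h(y)$ set
$$d=\max_K|H_1|,\qquad\delta=\sum_{k=1}^m\max_K|H_k|,\qquad\alpha=\alpha(y,h)=\frac{\delta-d}d.$$
The quantity $\alpha$ is affine invariant and measures how far $M$ is from being flat in the section. We have
\begin{equation}\label{delta}
\delta\gtrsim D^m,\qquad\alpha\lesssim D^2/d.
\end{equation}
Hence for any $y_j\in E$ and $h_j\to0$, a subsequence of the functions $\tilde H(z)=H(y_j+Az)/\delta$ converges smoothly on compact sets to a polynomial $P\ne0$ with $P(0)=0$. We call $P$ a \emph{limit polynomial}, and a limit polynomial \emph{at $y$} if $y_j=y$ for all $j$.

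For any $y$ near $E$, let $\Pi_y=\nabla H(y)^\perp$ and let $L_1\ge\dots\ge L_{n-1}$ be the axes of the John ellipsoid of $K_h(y)\cap\Pi_y$. With $d$ defined as above, $|K_h(y)|\sim d\prod L_i$. For a small fixed $\bar h$ set
$$G(y)=\sup_{h\le\bar h}\ \prod_{i=1}^{n-1}\max\Big\{1,\frac{\sqrt h}{L_i(y,h)}\Big\}.$$
Parametrize the level set $\{H=\tau\}$ by $\psi(s)=(s,q(s)+\tau)$. By \eqref{pull} we have $|K_h^\Phi|\lesssim\prod\min\{L_i,\sqrt h\}$, so $G\circ\psi\lesssim\Lambda$. In a fixed neighborhood of $E$, Lemma \ref{weak} gives
\begin{equation}\label{G}
\int_{\{H=\tau\}}G^{3/2}\,d\HH\le C\quad\text{for all }\tau.
\end{equation}
Directly from the definitions,
\begin{equation}\label{WG}
L_1\gtrsim D\quad\Longrightarrow\quad W\lesssim G\prod L_i.
\end{equation}

\begin{lem}\label{vitali}
Let $\nu$ be a finite Borel measure on $\R^n$ and let $Z\subset E$ satisfy $\nu(Z)=0$. Then for $\mu$-almost every $y\in Z$ we have $\nu(Q_h(y))=o(W(y,h))$ as $h\to0$.
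\end{lem}

\begin{proof}
Let $Z_k$ be the set of $y\in Z$ with $W\le k\nu(Q_h(y))$ for arbitrarily small $h$, and let $O\supset Z$ be open. For each $y\in Z_k$ choose such a cell inside $O$. By Lemma \ref{basic}(3), Vitali's selection according to heights gives disjoint cells $Q_{h_i}(y_i)$ such that the sets $y_i+\frac12K_{h_i}(y_i)$ cover $Z_k$. By \eqref{vol} the outer $\mu$-measure of $Z_k$ is at most $Ck\nu(O)$, which is arbitrarily small.
\end{proof}

\begin{prop}\label{cubic}
For $\mu$-almost every $y$, the terms of degree at least $3$ in any limit polynomial at $y$ depend only on $z_1$.
\end{prop}

\begin{proof}
Suppose this fails at $y$. Along a sequence of heights we then have $\delta\lesssim D^2D_2$, so $\delta/D\lesssim\sqrt{Dh}$ by Proposition \ref{setup}(4). The linear functions given by the vectors $\nabla H(y)$ and $D^2H(y)e_1$ are bounded by $C\delta/D$ on $K$. These vectors are uniformly independent, because $\nabla H(y)\cdot e_1\to0$ and $\det D^2q\ne0$. Every hyperplane contains a unit vector in their span. Hence $L_{n-1}\lesssim\sqrt{Dh}$ and $G\gtrsim D^{-1/2}$ throughout $Q_h(y)$.

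Also, $|\nabla_{z'}P|\ge c$ on some ball in $B_{c_0}$. At the corresponding points $d\sim\delta$. In normalized coordinates the level sets of $H$ have unit tangent vectors there with $z_1$-component bounded below, so $L_1\gtrsim D$. By \eqref{WG}, $G\gtrsim W\delta/|K|$ on a fixed fraction of $Q_h(y)$.

The measure $d\nu=G^{3/2}|H|^{-1+\frac1{4m}}dy$ is finite near $E$ by \eqref{G}, and $\nu(E)=0$. Using \eqref{delta},
$$\nu(Q_h(y))\gtrsim W\,D^{-1/4}\,\delta^{\frac1{4m}}\gtrsim W$$
along the sequence. We conclude by Lemma \ref{vitali}.
\end{proof}

\section{Growth of eccentricity}
In this section we show that $M$ is never flat in a small section at a point of $E$. We first introduce the family which contains the limits in the flat case.

\begin{defi}
A pair $(\bar u,\bar v)$ of Legendre conjugate convex functions, with values in $[0,+\infty]$ and vanishing at $0$, belongs to $\mathcal S$ if the section $K_1(0)$ of $\bar v$ is bounded with non-empty interior, and $\nabla\bar u$ pushes $\lambda\chi_X\,dx$ forward to $\chi_Y\,dy$. Here $\lambda>0$ is a constant,
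$$X=\operatorname{int}\{\bar u<\infty\},\qquad Y=\Gamma\cap\operatorname{int}\{\bar v<\infty\},$$
and $\Gamma$ is either $\R^n$ or an open half-space with $0\in\partial\Gamma$.
\end{defi}

Limits of convex functions are taken in the sense of epigraphs. This convergence commutes with the Legendre transform and is locally uniform in the interior of the domain of the limit, see \cite[Chapters 7 and 11]{RW}.

\begin{lem}\label{compact}
Let $(\tilde u_j,\tilde v_j)$ be either normalizations at $0$ of a pair in $\mathcal S$, or normalizations of $(u,v)$ whose limit polynomial is a power $\ell^k$ of a linear function. Then a subsequence converges to a pair in $\mathcal S$, and the sections $K_t(0)$ converge for each $t>0$.
\end{lem}

\begin{proof}
We have $\tilde v_j\ge0=\tilde v_j(0)$ and $K_1(0)\sim B_1$. So a subsequence converges to a function $\bar v$ which is finite near $0$, and the sections converge. Let $\bar u=\bar v^*$.

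The target densities are bounded and converge to some $\chi_\Gamma$ in $L^1_{loc}$ of the interior of $\{\bar v<\infty\}$. By the continuity of $f$, the source densities are $\lambda_j(1+o(1))$ on bounded parts of $\{\tilde u_j<\infty\}$, for some constants $\lambda_j$. The two inclusions in Lemma \ref{basic}(2) give $\lambda_j\sim1$, and we may assume $\lambda_j\to\lambda$.

The transport plans converge locally to a measure on the graph of $\partial\bar u$ whose marginals have bounded densities. The gradients are uniformly bounded on compact subsets of the interiors of the two limit domains, so no mass is lost there. Since boundaries of convex sets are null, the marginals are $\lambda\chi_X$ and $\chi_Y$.
\end{proof}

The next lemma rests on a version of the monotonicity formula of Collins-Tong \cite{CT}. We include a proof, since our domains may be unbounded.

\begin{lem}\label{homog}
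Let $(\bar u,\bar v)\in\mathcal S$ and $\eps>0$. For all small $t$, the sections of $\bar v$ at $0$ satisfy
$$t^{\frac12+\eps}K_1\subset K_t\subset t^{\frac12-\eps}K_1.$$
\end{lem}

\begin{proof}
Let $\pi$ be the transport plan, and $\psi=x\cdot y=\bar u(x)+\bar v(y)$ on its support. Set
$$I(a)=a^{n/2}\int e^{-a\psi}\,d\pi,\qquad a>0.$$
As in \eqref{vol} we have $|\{\bar u\le t\}|\lesssim t^{n/2}$, hence $I$ is bounded.

A ray $x=s\theta$ that meets $X$ does so for $s$ in an interval $(0,s_*)$. On almost every such ray, $\psi=s\,\partial_s\bar u$ is nondecreasing and $s\,\partial_s\psi=\psi+D^2\bar u\,x\cdot x$ almost everywhere, with the Hessian in the sense of Alexandrov. Integrating by parts,
\begin{equation}\label{ray}
n\int_0^{s_*}e^{-a\psi}s^{n-1}ds\ge a\int_0^{s_*}(\psi+D^2\bar u\,x\cdot x)\,e^{-a\psi}s^{n-1}ds.
\end{equation}
Equality requires that $\psi$ be locally absolutely continuous on the ray and that $s^ne^{-a\psi}\to0$ as $s\to s_*$. The same inequality holds for $\bar v$ in $Y$, which is convex with $0\in\overline Y$. The two Hessians are inverse to each other $\pi$-almost everywhere, so
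$$D^2\bar u\,x\cdot x+D^2\bar v\,y\cdot y\ge2\psi,$$
with equality only if $y=D^2\bar u\,x$. Integrating over the rays and adding, we obtain $2n\int e^{-a\psi}d\pi\ge4a\int\psi e^{-a\psi}d\pi$. This says that $I'\ge0$.

If $I$ is constant, then on almost every ray $s\,\partial_s\psi=2\psi$ and $s_*=\infty$. In that case $\bar u$ and $\bar v$ are homogeneous of degree $2$.

Normalizing at height $t$ replaces $I(a)$ by a constant multiple of $I(a/t)$. Since $I$ has a positive finite limit at infinity, every limit of normalizations as $t\to0$ has constant $I$. Here we use Lemma \ref{compact} and dominated convergence, as $\tilde u\ge c|x|-1$. These limits are homogeneous of degree $2$. Therefore $K_{t/2}$ lies between $(2^{-1/2}\pm o(1))K_t$ as $t\to0$, and the lemma follows.
\end{proof}

As in \cite[Lemma 5.2]{SY}, compactness turns this into an estimate at a controlled scale.

\begin{prop}\label{ecc}
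Given $\eps>0$ there is $\eta>0$ with the following property. Let $y\in E$ and $h\le\eta$, and suppose that $\sum_{k\le m}H_k(Az)/\delta$ is within $\eta$ of a power of a linear function in $B_1$. Then for some $t\in[\eta,\frac12]$,
$$t^{\frac12+\eps}K_h(y)\subset K_{th}(y)\subset t^{\frac12-\eps}K_h(y).$$
Powers are understood to have exponent between $1$ and $m$.
\end{prop}

\begin{proof}
Otherwise take counterexamples with $\eta\to0$. By Lemma \ref{compact} a subsequence of their normalizations converges to a pair in $\mathcal S$. This pair satisfies the inclusions with $\eps/2$ for some fixed $t\le\frac12$, by Lemma \ref{homog}. Since the sections converge, we reach a contradiction.
\end{proof}

Next we use that all gradients of $u$ in $U_1$ lie in $\overline U_2$.

\begin{lem}\label{grad}
Let $y\in E$, let $h$ be small and let $\ell\neq0$ be linear. There is $p=\tau w$ with $w\in K_h(y)$, $\tau\ge c$ and
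$$H(y+p)\ge0,\qquad\ell(w)\ge c\max_{K_h(y)}\ell,\qquad v_y(p)\lesssim\tau h.$$
Moreover, $p\to0$ as $h\to0$.
\end{lem}

\begin{proof}
In normalized coordinates $S=\{\tilde u\le1\}$ lies in $B_C$ and contains a ball of radius $c$. So there is a point $\xi\in\partial S$ with a unique outer normal, making an angle at most $\frac\pi2-c$ with the gradient of $\ell$. Choose $\tilde p\in\partial\tilde u(\xi)$ which is a limit of gradients lying in the normalized target. Then $\tilde p$ is a multiple of this normal, $\tilde p\cdot\xi\ge1$, and $\tilde v(\tilde p)\le\tilde p\cdot\xi\le C|\tilde p|$. We take $p=A\tilde p$. Finally $y+p\in\partial u(S_h(y))$, and $S_h(y)$ shrinks to a point where $u$ is differentiable.
\end{proof}

\begin{thm}\label{nonflat}
There is $\alpha_0>0$ such that $\alpha(y,h)\ge\alpha_0$ for all $y\in E$ and all small $h$, uniformly in $y$.
\end{thm}

\begin{proof}
Let $\eps=\frac1{100}$. If $h$ and $\alpha_0$ are small and $\alpha(y,h)<\alpha_0$, then Proposition \ref{ecc} applies, and
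$$\alpha(y,th)\le t^{1-2\eps}t^{-\frac12-\eps}\alpha(y,h)\le\alpha(y,h).$$
So we can iterate, and for all small $h$,
$$B_{ch^{1/2+\eps}}\subset K_h(y)\subset B_{Ch^{1/2-\eps}}.$$
Let $p_h$ be given by Lemma \ref{grad} with $\ell=-H_1$, and let $\omega_h=p_h/|p_h|$. From $0\le H(y+p_h)\le H_1(p_h)+C|p_h|^2$ we get
\begin{equation}\label{wall}
|p_h|\gtrsim|H_1(\omega_h)|\gtrsim h^{2\eps}.
\end{equation}
Also $\tau\lesssim h^{-1/2-\eps}$, so $v_y(p_h)\lesssim h^{1/2-\eps}$. Proposition \ref{setup}(4) gives
$$|\omega_h\wedge\omega_{h/2}|\lesssim h^{\frac14-\frac\eps2-4\eps}\le h^{1/5}.$$
Thus along dyadic heights $\omega_h=\pm e+O(h^{1/5})$ for a fixed vector $e$. The second inequality in \eqref{wall} forces $H_1(e)\ne0$, and then the first gives $|p_h|\ge c$. This contradicts $p_h\to0$.
\end{proof}

In particular $d\le\delta\lesssim D^2$. Since $h^{n/2}\lesssim|K|\lesssim dD^{n-1}$, we have on $E$
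\begin{equation}\label{long}
\delta\lesssim D^2,\qquad D/\sqrt h\to\infty\quad\text{as }h\to0.
\end{equation}

\section{Tangential sections}
Here we show that the long axis must become tangent to $M$. Convergence of pieces of hypersurfaces always means $C^1$ convergence of graphs over a fixed disc, in normalized coordinates.

\begin{defi}\label{tang}
A point $y\in E$ is \emph{tangential} if there are $h_j\to0$ and pieces $N_j\subset M\cap Q_{h_j}(y)$ converging to a hypersurface $N$, such that $L_1(\cdot,h_j)\ge cD(y,h_j)$ on $N_j$ for some $c>0$.
\end{defi}

\begin{thm}\label{ae}
$\mu$-almost every point of $E$ is tangential.
\end{thm}

The idea is that a transversal sheet of $M$ through $y$ stays transversal and becomes flat, against Theorem \ref{nonflat}. Care is needed because several sheets may collapse onto each other after normalization, or there may be no sheet at all. The last possibility confines $y$ near a set of codimension two at every scale, and is excluded by counting cells.

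We call $y\in E$ \emph{exceptional} if it satisfies the conclusion of Proposition \ref{cubic} and is not tangential.

\begin{lem}\label{trans}
Let $y$ be exceptional and let $P$ be a limit polynomial at $y$ along $h_j$.
\begin{enumerate}
\item If pieces of $M$ converge to $N\subset B_{c_0}$, then $z_1$ is constant on $N$ and $D_2/D\to0$.
\item If $z_1$ divides $P$, then $P=P_0(z_1)+z_1\,b\cdot z'$ with $|b|\le C(n)|P_0'(0)|$.
\end{enumerate}
\end{lem}

\begin{proof}
If $D_2\gtrsim D$ along a subsequence, then $L_1\gtrsim D$ in the whole cell, since every hyperplane meets the span of $e_1,e_2$. If $z_1$ is not constant on $N$, then $L_1\gtrsim D$ on smaller pieces. In both cases $y$ would be tangential.

The form of $P$ in (2) comes from Proposition \ref{cubic}. If $c_0|b|>|P_0'(0)|$, then $P/z_1$ vanishes at a point of $B_{c_0}\cap\{z_1=0\}$. Nearby, its zero set is a graph in the direction $b$, on which $z_1$ is not locally constant. Where $z_1\ne0$ we have $\nabla P\ne0$ on this graph, so pieces of $M$ converge to it. This contradicts (1).
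\end{proof}

Fix $y$. The function $D(h)$ is continuous by Lemma \ref{basic}(1), and we denote by $h'$ a height with $D(h')=D(h)/2$. In the normalized coordinates of height $h$, we have $\max_{K_{h'}}|z_1|\le\frac12$, and this maximum tends to $\frac12$ if $D_2/D\to0$. If in addition the tangent plane of $M$ at $y$ converges to $\{z_1=0\}$, then $d(h')/d(h)\to\frac12$, so eventually
\begin{equation}\label{third}
d(h')\ge d(h)/3.
\end{equation}
Notice that \eqref{third} cannot hold along an infinite chain $h,h',h'',\dots$. Indeed, $D^2/d$ would tend to $0$, contradicting \eqref{delta} and Theorem \ref{nonflat}.

\begin{lem}\label{crit}
If $y$ is exceptional, then $\nabla P(0)=0$ for every limit polynomial at $y$.
\end{lem}

\begin{proof}
We must show that $\alpha(h)\to\infty$. Consider any sequence $h\to0$ along which $\alpha$ is bounded. A limit polynomial has $\nabla P(0)\ne0$, so $M$ converges to $\{P=0\}$ near $0$. By Lemma \ref{trans}, this hypersurface is $\{z_1=0\}$, $D_2/D\to0$, and $P$ has the form in (2). When we pass from $K_h$ to $K_{h'}$, the quantity $d$ is asymptotically halved. The terms of $P_0$ of degree at least $2$ are divided by at least $4$, and the term $z_1b\cdot z'$ contributes at most $Cd$.

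Consequently there is $C_1=C_1(n)$ such that for each $\bar\alpha$ and all sufficiently small $h$, the bound $\alpha(h)\le\bar\alpha$ implies \eqref{third} and $\alpha(h')\le\frac12\alpha(h)+C_1$. If $\liminf\alpha<\infty$, we take $\bar\alpha>\max\{2C_1,\liminf\alpha\}$ and obtain an infinite chain.
\end{proof}

To follow one sheet among several collapsing ones, we complexify. Let $H^y$ be the Taylor polynomial of $H$ at $y$ of degree $30m$. Its normalizations have the same limits $P$, uniformly on bounded sets of $\C^n$. For $z\in\C^n$ let
$$\|z\|_K=\max\{|\ell(z)|:\ \ell\text{ real linear},\ \ell\le1\text{ on }K\},\qquad K^\C=\{\|z\|_K<1\}.$$

\begin{lem}\label{cluster}
Let $y\in E$, $K=K_h(y)$ with $h$ small, and $y^*\in M\cap(y+K)$. Each of the sets $M\cap(y+K)$ and $\{H^{y^*}=0\}\cap(y+K^\C)$ is covered by $C$ balls of radius $C\rho$, where $\rho=h^{1/(3m)}$.
\end{lem}

\begin{proof}
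By Proposition \ref{setup}(4), $D_2\lesssim h^{1/3}$. So the points in question are $y+te_1+O(h^{1/3})$, where $|t|\le D$ and $H$, respectively $H^{y^*}$, is $O(h^{1/3})$ at $y+te_1$. For some $k\le m$, the $k$-th derivative in $t$ is bounded below. In the real case such $t$ lie in $C$ intervals of length $Ch^{1/(3k)}$. In the complex case the polynomial in $t$ has bounded coefficients, so near $0$ its modulus is comparable to a product of at most $m$ factors $|t-t_i|$, and we conclude in the same way.
\end{proof}

In particular, connected subsets of these sets have diameter $\lesssim\rho$. In a ball of radius $C\rho$, the function $H$ and its Taylor polynomials at real points of the ball differ by $O(h^{10})$ in $C^1$, and the same holds for the polynomials in the complex ball. Their zero sets are graphs in the $y_n$ direction, and $\|A^{-1}\|\lesssim1/h$. Thus in such a ball
\begin{equation}\label{close}
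\text{these zero sets are $O(h)$-close in $C^1$, in normalized coordinates.}
\end{equation}

\begin{defi}
For $0<\sigma\le\frac1{100}$, a point $y\in E$ is \emph{$\sigma$-regular at height $h$} if, with $K=K_h(y)$, there is a holomorphic function $F$ on $\sigma K^\C$, real at real points, whose zero set is contained in $\{H^y(y+\cdot)=0\}$ and which satisfies
\begin{equation}\label{reg}
|F(z)-\ell(z)|\le\tfrac14\|z\|_K\quad\text{for a real linear $\ell$ with }\max_K\ell=1.
\end{equation}
\end{defi}

\begin{lem}\label{sheet}
An exceptional point is not $\sigma$-regular at any sufficiently small height.
\end{lem}

\begin{proof}
Suppose $y$ is $\sigma$-regular at height $h_0$, and let $V$ be the corresponding zero set. Since sections are nested, $V$ is a closed analytic hypersurface of $\sigma K_h^\C$ for all $h\le h_0$. Let $s=\sigma/4$. Call $h\le h_0$ \emph{good} if $V\cap sK_h^\C$ is the zero set of a holomorphic function $F$ on $sK_h^\C$, real at real points, satisfying \eqref{reg} with $K=K_h$. Clearly $h_0$ is good. We claim that if $h_0$ is small and $h$ is good, then $h'$ is good and \eqref{third} holds. This gives an infinite chain and proves the lemma.

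It suffices to check the claim along a subsequence of any sequence of such pairs $(V,h)$ with $h\to0$. We use the normalized coordinates of height $h$, and assume that $K=K_h$, $F$, $\ell$ and $\tilde H$ converge. By \eqref{reg}, the real part of $V$ converges near $0$ to a smooth hypersurface, and so does a piece of $M$ by \eqref{close}. By Lemma \ref{trans}(1) the limit is $\{z_1=0\}$ and $D_2/D\to0$. This gives \eqref{third}. It also shows that $z_1$ divides $P$, so $P=P_0(z_1)$ by Lemmas \ref{trans}(2) and \ref{crit}.

In the limit, \eqref{reg} gives $|\ell|\le\frac14\|\cdot\|_K$ on $\{z_1=0\}$. Since $\|(0,z')\|_K\le2\|z\|_K$, we get $|\ell(1,0)|\ge\frac12$. Hence $V$ meets the disc $\{|z_1|<s,\ z'=0\}$ only at the origin, and transversally.

Choose $r\in(s/2,s)$ which is not the modulus of a root of $P_0$, and let
$$\Omega=\{|z_1|<r\}\times\{\|(0,z')\|_K<2s\}\subset\sigma K^\C.$$
On $V\cap\overline\Omega$ the coordinate $z_1$ is within $o(1)$ of a root of $P_0$. Therefore $V\cap\Omega$ projects properly to the second factor and is a branched cover of it. By the previous paragraph it has one sheet. So it is a holomorphic graph $z_1=\phi(z')$ with $\phi(0)=0$, and $\phi\to0$ uniformly because the base is connected. The Schwarz lemma gives $|\phi(z')|\le o(1)\|z\|_K\le o(1)\|z\|_{K_{h'}}$. Since $sK_{h'}^\C\subset\Omega$, the function $(z_1-\phi(z'))/\max_{K_{h'}}z_1$ shows that $h'$ is good.
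\end{proof}

We will use the Yomdin-Gromov lemma (see \cite{Gr}, \cite{Bu}). It states that a semialgebraic subset of a fixed ball, of dimension at most $k$, is covered by the images of $C$ maps from $[0,1]^k$ with $C^2$ norm at most $C$. The constant depends only on the ball and on the number and degrees of the polynomials defining the set.

\begin{lem}\label{count}
There is $C_0$ such that for each small $t$ there is $\sigma>0$ with the following property. Let $y_0\in E$ and let $h$ be small. If no point of $Z\subset E\cap Q_h(y_0)$ is $\sigma$-regular at height $h$, then $Z$ is covered by $C_0t^{-\frac{n-2}2}$ cells $Q_{th}(y)$ with $y\in Z$.
\end{lem}

\begin{proof}
By Lemma \ref{cluster} we may assume that $Z$ lies within $C\rho$ of a point $y^*\in Z$. Let $R(z)$ be the square-free part of $H^{y^*}(y_0+Az)$, scaled so that its largest coefficient is $\pm1$. Choose a real point $z^*$ with $z_1^*\ge2$, $|z^*|\le C$ and $|R(z^*)|\ge c$. The projective change of variables
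$$z=z^*+\frac{(-1,w')}{w_1}$$
has bounded distortion on the normalized $K^\C$. The polynomial $\hat R(w)=w_1^{\deg R}R(z)/R(z^*)$ is square-free and monic in $w_1$, with bounded coefficients. Let $\Delta(w')\not\equiv0$ be its discriminant in $w_1$, again scaled to have largest coefficient $\pm1$.

Fix $\eta$ small. By \eqref{close}, each $y\in Z$ is $O(h)$-close to a real zero $w$ of $\hat R$. Suppose $|\Delta(w')|\ge\eta$. Then over the complex ball of radius $c\eta$ around $w'$ the roots are distinct, holomorphic and bounded. The one through $w$ is real at real points, and its derivatives are bounded in terms of $\eta$ on a smaller ball. By Lemma \ref{cluster} and \eqref{close}, $\{H^y=0\}$ contains a graph through $y$ with similar bounds. Since $K_h(y)\sim K_h(y_0)$, the point $y$ is $\sigma$-regular for some $\sigma=\sigma(\eta)$.

With this $\sigma$ we must have $|\Delta(w')|<\eta$. The maximum of $|\Delta|$ on a real ball of radius $r$ around $w'$ is at least $cr^{\deg\Delta}$, and roots of monic polynomials are H\"older continuous in the coefficients. Hence $w$ is within $C\eta^c$ of the set
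$$\{(\operatorname{Re}\zeta,w'')\ |\ w''\in\R^{n-1},\ |\Delta(w'')|=\eta,\ \hat R(\zeta,w'')=0\}.$$
This set is semialgebraic, of dimension at most $n-2$, with complexity bounded in terms of $n$ and $m$. Choose $\eta$ so that $C\eta^c\ll t^2$, and return to the $z$ variables. We conclude by the Yomdin-Gromov lemma and Lemma \ref{cover}, applied to a Lipschitz convex extension of $\tilde v$ from the normalized $\frac12K_h(y_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ae}]
By Proposition \ref{cubic} it suffices to show that the exceptional points form a $\mu$-null set. Let $\gamma=1/(3m+3)$.

\textit{Step 1: At $\mu$-almost every exceptional point, $D(h)\ge h^\gamma$ for all small $h$.}
Fix a small $t$ with $C_0t^\gamma<1$, and $\sigma$ as in Lemma \ref{count}. By Lemma \ref{sheet} it is enough to consider, for each small $h_0$, the set $Z$ of points that are not $\sigma$-regular at any height $h\le h_0$. Let $h_k=t^kh_0$. By iteration, $Z$ is covered by $CC_0^kh_k^{-(n-2)/2}$ cells of height $h_k$. By \eqref{vol}, the cells containing a point with $D(h_k)\le h_{k-1}^\gamma$ have total $\mu$-measure at most $C(C_0t^\gamma)^k$. The Borel-Cantelli lemma gives the claim.

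\textit{Step 2: No point of $E$ satisfies $D(h)\ge h^\gamma$ for all small $h$.}
At such a point $D_2\lesssim h^{1/3}\le D^{m+1}$. The direction $\pm e_1$ changes by $O(D^m)$ between the heights $h$ and $h'$. So it converges to some $\pm e$, and $K_h\subset\R e+B_{CD^{m+1}}$. Let $k\le m$ be the first index with $H_k(e)\ne0$. Then
\begin{equation}\label{line}
H(y+re+\zeta)=H_k(e)r^k+O(|r|^{k+1}+|\zeta|).
\end{equation}
If $k$ is odd or $H_k(e)>0$, every limit polynomial at $y$ is $(\pm z_1)^k$. Proposition \ref{ecc} then applies at all small heights and gives $D\lesssim h^{1/3}$, a contradiction.

If $k$ is even and $H_k(e)<0$, we apply Lemma \ref{grad} with $\ell(w)=e\cdot w$. We find $p=re+O(rD^m)$ with $cD\le r\to0$ and $H(y+p)\ge0$. This contradicts \eqref{line}.
\end{proof}

\section{Proof of the main result}
We now blow up at a tangential point. The first lemma describes the limit, and the second shows that it cannot exist.

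\begin{lem}\label{blow}
In suitable coordinates $(t,\zeta,z_n)\in\R\times\R^{n-2}\times\R$ there are a piece of smooth hypersurface $N=\{z_n=\bar q(t,\zeta)\}$ and a convex function $\bar v$, finite near $N$, with the following properties.
\begin{enumerate}
\item $\bar q=p(t)+t\,b\cdot\zeta$ for a constant vector $b$. The function $\varphi(t,\zeta)=\bar v(t,\zeta,\bar q)$ is a uniformly convex quadratic polynomial in $\zeta$. If $b\ne0$, then $D^2_\zeta\varphi$ is constant.
\item There is no $z\in N$ such that $\bar v(z+w)+\bar v(z-w)-2\bar v(z)\ge c|w|^2$ for some $c>0$ and all small $w\in T_zN$.
\item $\bar v$ is differentiable at each point of $N$, and $\HH(\nabla\bar v(N'))>0$ for every non-empty open $N'\subset N$.
\item The \MA measure of $\bar v$ vanishes on one side of $N$.
\end{enumerate}
\end{lem}

\begin{proof}
\textit{Step 1: Choice of the point.}
In a cell, the area element of $M$ is comparable to $\prod L_i$ times the area element in normalized coordinates. So for $N_j$ as in Definition \ref{tang} and Borel $Z\subset N_j$, \eqref{WG} gives
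\begin{equation}\label{area}
\int_ZG\,d\HH\gtrsim W\cdot(\text{normalized area of }Z).
\end{equation}
By Theorem \ref{ae} and Lemma \ref{vitali} with $\nu=G\,\HH|_M$, the measure $\mu$ is absolutely continuous with respect to $\HH|_M$. We restrict $E$ to a compact set of positive measure where the density is bounded below. Proposition \ref{setup} then holds with $\mu=\HH|_E$.

The function $v(s,q(s))$ is semiconvex, hence twice differentiable almost everywhere, and $v$ is differentiable on $E$. By the theorems of Egorov and Lusin, after restricting $E$ once more we have
\begin{equation}\label{exp}
v_y(w)=\tfrac12B(y)w\cdot w+o(|w|^2),\qquad w\in\Pi_y,
\end{equation}
uniformly for $y\in E$, with $B$ continuous. In particular $L_i\gtrsim\sqrt h$ on $E$.

By Lemma \ref{vitali} with $\nu=G\,\HH|_{M\setminus E}$, we can choose a tangential point, say $0\in E$, at which $\nu(Q_h)=o(W)$ and Proposition \ref{cubic} holds. Let $h=h_j$ and $N_j\to N$ be as in Definition \ref{tang}. By \eqref{area} the normalized area of $N_j\setminus E$ tends to $0$. Thus every point of $N$ is a limit of points of $E\cap N_j$. Passing to a subsequence, $(\tilde u,\tilde v)\to(\bar u,\bar v)$ and $\tilde H\to P$.

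\textit{Step 2: Shape of the sections.}
For any open $N'\subset N$, the corresponding part of $E\cap N_j$ has measure $\gtrsim W$, since $\prod L_i\gtrsim W$ there. On the other hand, $\nabla\tilde v$ is bounded on the cell. By Proposition \ref{setup}(2), the part of $E$ on which $\nabla\tilde v$ lies in a given ball of radius $r$ has measure
$$\lesssim r^{n-1}|S_h|D/h\lesssim r^{n-1}W.$$
We push $W^{-1}\mu$ forward by $\nabla\tilde v$ from slightly smaller pieces and pass to the limit. This gives a non-zero measure on $\partial\bar v(N')$ with mass $\lesssim r^{n-1}$ in balls of radius $r$. Together with the case $r\sim1$, we obtain
\begin{equation}\label{nondeg}
\HH(\partial\bar v(N'))>0,\qquad|S_h|\sim|K_h|\sim h^{n/2},
\end{equation}
and $\prod L_i\lesssim W$ at some point of $E\cap N_j$.

At that point $L_i\lesssim\sqrt h$ for $i\ge2$, while $L_1/\sqrt h\to\infty$ by \eqref{long}. By \eqref{exp}, the kernel of $B(0)$ is a line $\R e$, $|e|=1$. Consequently, for all $y\in E\cap N_j$,
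\begin{equation}\label{slice}
K_h(y)\cap\Pi_y\cap e^\perp\sim B_{\sqrt h}\cap\Pi_y\cap e^\perp,\qquad d(y,h)\sim h/D,
\end{equation}
and the direction of the long axis of $K_h(y)\cap\Pi_y$ tends to $\pm e$. Hence a subsequence of the linear functions $e\cdot Az/D$ converges to a linear function $t(z)$ which is non-zero on each tangent plane of $N$. If $D_2/D\to0$, then $t=\pm z_1$.

We claim that $\nabla P\not\equiv0$ on $N$. If $D_2^2\gtrsim\delta$ along a subsequence, then $\delta\lesssim h/D\sim d(y,h)$ by Proposition \ref{setup}(4), and the claim follows since $|\nabla\tilde H|\sim d(y,h)/\delta$. Otherwise $D_2^2=o(\delta)$. Then $P$ is affine in $z'$, and $t=\pm z_1$ by \eqref{long}. If $P$ and $\nabla P$ vanished on $N$, the coefficients of this affine function would vanish for $z_1$ in an interval, and so $P=0$. This proves the claim.

We shrink $N$ so that $\nabla P\ne0$ on it. It follows that $\delta\sim h/D$. Property (4) holds on the side $\{P<0\}$. Indeed, $\partial v$ maps the cell into $U_1$, and $\partial u(x)\subset U_2$ for almost every $x\in U_1$.

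\textit{Step 3: Proof of (1).}
By \eqref{exp} and \eqref{slice}, for each $z\in N$ the restriction of $\bar v$ to $z+(T_zN\cap\{t=0\})$ is a uniformly convex quadratic polynomial.

Suppose first that $D_2/\sqrt h\to\infty$ along a subsequence. The normalized coordinates $z_1,z_2$ of a vector of length $O(\sqrt h)$ tend to $0$. So \eqref{slice} gives $T_zN\cap\{t=0\}=\{z_1=z_2=0\}$ for all $z\in N$. Thus $N$ is a piece of a cylinder over a curve, and (1) holds with $b=0$.

Suppose now that $D_2\lesssim\sqrt h$. We may assume $e_1\to e$. Let $\nu_0$ be the unit normal to $M$ at $0$. We have $K_h\cap e^\perp\subset B_{C\sqrt h}$, and $K_h$ contains a ball of radius $c\sqrt h$ in $\Pi_0\cap e^\perp$. By \eqref{nondeg}, the coordinates defined by
$$y=Dt\,e_1+\sqrt h\,\zeta+\frac hD\,z_n\nu_0,\qquad\zeta\in\Pi_0\cap e^\perp,$$
are uniformly equivalent to the normalized ones. In these coordinates $H/\delta$ has no linear term in $\zeta$, and the coefficient of $z_n$ is comparable to $1$. The terms of order at least two in $(\zeta,z_n)$, and the terms $t^kz_n$ with $k\ge1$, are $O(D)$. The terms $t^k\zeta_i$ with $k\ge2$ disappear in the limit by Proposition \ref{cubic}. So $P$ is a multiple of $z_n-p(t)-t\,b\cdot\zeta$. Since $\Pi_y\to\Pi_0$ and $B(y)\to B(0)$, the matrix $D^2_\zeta\varphi$ is the restriction of $B(0)$ to $\Pi_0\cap e^\perp$.

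We call the flat pieces $N\cap\{t=const\}$ the \emph{leaves} of $N$.

\textit{Step 4: Proof of (2).}
Suppose the inequality in (2) holds at $z$, and take $y_j\in E\cap N_j$ converging to $z$. We work in the normalized coordinates of $K_{h_j}(0)$. Let $\nu_j$ be the unit normal to $M$ at $y_j$ in these coordinates, and $K^\tau=K_{\tau h_j}(y_j)$. Let $d_\tau$ be the maximum of $w\cdot\nu_j$ on $K^\tau$, attained at $w_\tau$.

Fix $\tau_0$ small. For $j$ large and $\tau\in[\tau_0,1]$ we have $K^\tau\cap\nu_j^\perp\subset B_{C\sqrt\tau}$, with $C$ independent of $\tau_0$. By \eqref{vol} and \eqref{nondeg}, $|K^\tau|\gtrsim\tau^{n/2}$, so $d_\tau\gtrsim\sqrt\tau$. If $w\in K^\tau$, then $w-(w\cdot\nu_j/d_\tau)w_\tau\in2K^\tau\cap\nu_j^\perp$. Taking $w=w_{\tau/2}$, we see that $|w_\tau|/d_\tau$ increases by at most $C$ when $\tau$ is halved. Therefore
$$|w|\le C|\log\tau_0|\,|w\cdot\nu_j|+C\sqrt{\tau_0}\qquad\text{for }w\in K^{\tau_0}.$$
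The sets $K^\tau$ shrink to a point, so there is a largest $\tau\le\tau_0$ for which the outer radius $r$ of $K^\tau$ is at most $\tau_0^{1/4}$. Either $\tau=\tau_0$ or $r=\tau_0^{1/4}$, and in both cases $r\lesssim|\log\tau_0|d_\tau$. As $\nabla P(z)\ne0$,
$$\alpha(y_j,\tau h_j)\lesssim r^2/d_\tau\lesssim\tau_0^{1/4}|\log\tau_0|.$$
This contradicts Theorem \ref{nonflat} if $\tau_0$ is small.

\textit{Step 5: Proof of (3).}
In view of \eqref{nondeg}, only the differentiability remains. We adapt the argument of \cite[Lemma 2.3]{Mo}. By \eqref{nondeg}, $\det D^2\bar u\ge c$ in the interior of $\{\bar u<\infty\}$, which is not empty. So all sections of $\bar u$ of height $\tau$ have non-empty interior and volume $\lesssim\tau^{n/2}$, see \cite[Lemma 2.2]{Mo}. By Lemma \ref{basic}(1), at any point with a subgradient the symmetric sections of $\bar v$ are bounded and
\begin{equation}\label{limvol}
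|K_\tau|\gtrsim\tau^{n/2}.
\end{equation}

Suppose two subgradients at $z\in N$ differ by $\xi\ne0$. Let $l$ be the supporting affine function whose slope is their average, so that $(\bar v-l)(z+w)\ge\frac12|\xi\cdot w|$. By (1), $\xi$ is orthogonal to the leaf. If $\xi$ is not normal to $N$, then on the tangent plane $\bar v-l$ is bounded below by $c|t|$ and by $c|\zeta|^2-C|t|$, in coordinates centered at $z$. This contradicts (2).

So $\xi$ is normal to $N$. Then $K_\tau(z)$ has width $\lesssim\tau$ in the normal direction, and its slice along the leaf has radius $\lesssim\sqrt\tau$. By \eqref{limvol}, the extent of $K_\tau(z)\cap T_zN$ in $t$ is bounded below as $\tau\to0$. Hence $\bar v=l$ on a segment centered at $z$, tangent to $N$ and transversal to the leaf. Let $\mathcal L$ be the line containing it. For small $w$ along $\mathcal L$ and $w'$ along the leaf, convexity gives
$$(\bar v-l)(z+w+w')\ge2(\bar v-l)(z+w'/2)\ge c|w'|^2.$$
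Together with the linear growth in the normal direction, this yields $\bar v-l\ge c\operatorname{dist}(\cdot,\mathcal L)^2$ near $z$. By convexity the same holds on any bounded set, with a smaller $c$.

Since $K_1(z)$ is bounded, the interval $\mathcal L\cap\{\bar v=l\}$ has an endpoint $z^*$. The two lower bounds for $\bar v-l$ show that the projection of $K_\tau(z^*)$ along $\mathcal L$ has measure $\lesssim\tau\cdot\tau^{(n-2)/2}$. Its longest chord parallel to $\mathcal L$ is the central one, whose length tends to $0$ because $z^*$ is an endpoint. This contradicts \eqref{limvol}.
\end{proof}

\begin{lem}\label{rigid}
No convex function has the properties (1)--(4) of Lemma \ref{blow}.
\end{lem}

\begin{proof}
We parametrize $N$ by $s=(t,\zeta)\mapsto z(s)$, and write
$$\kappa=\partial_{z_n}\bar v,\qquad\nu=(-\nabla\bar q,1),\qquad x=\nabla\bar v=(\nabla\varphi,0)+\kappa\nu.$$
These functions are continuous on $N$. By differentiability, for a fixed $s_0$ the restriction of $\bar v$ to the tangent plane at $z(s_0)$ equals $\varphi-\kappa(s_0)\bar q$, up to an affine function and an error $o(|s-s_0|^2)$.

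\textit{Step 1: $\varphi\in C^2$.}
The function $\varphi$ is Lipschitz and semiconvex. Its coefficients as a polynomial in $\zeta$ are Lipschitz in $t$, so $\nabla_\zeta\varphi$ is Lipschitz. If some $\varphi(\cdot,\zeta)$ could be touched from below by a parabola of large opening, then by (1) the function $\varphi-\kappa(s_0)\bar q$ would separate quadratically from its tangent plane at the contact point $s_0$. This is excluded by (2). Hence the coefficients are $C^{1,1}$ in $t$. By convexity and (2), the matrix
$$\mathcal A=D^2\varphi-\kappa D^2\bar q$$
is nonnegative and singular almost everywhere. Its $\zeta\zeta$ block is positive, so the equation $\det\mathcal A=0$ expresses $\varphi_{tt}$ through continuous functions. Thus $\varphi\in C^2$, and the kernel of $\mathcal A$ is spanned by a continuous vector field $e=(1,\omega)$. We call its integral curves \emph{characteristics}. They exist through every point and are parametrized by $t$.

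\textit{Step 2: There is no open set in which $x$ is constant along characteristics.}
Otherwise take a small open $N'$ such that each point lies on a characteristic defined for $|t-t_0|\le r$, along which $x$ is constant. Write $x=(x_1,\hat x)$, where $x_1$ is dual to $t$. Monotonicity of $\nabla\bar v$, applied to opposite ends of two such curves, gives $2r|x_1-x_1'|\le C|\hat x-\hat x'|$. So $\nabla\bar v(N')$ is a Lipschitz graph over a subset of the image of the leaf $\{t=t_0\}$ under
$$\hat x=(\nabla_\zeta\varphi-\kappa t_0b,\ \kappa).$$
Since $\nabla_\zeta\varphi$ is an affine bijection in $\zeta$, this is a linear image of the graph of a continuous function. It is therefore null in $\R^{n-1}$, which contradicts (3).

\textit{Step 3: $D^2\bar q\,e\cdot e\equiv0$ and $b\ne0$.}
Along a characteristic $s(t)$, the derivative of $\nabla(\varphi-\kappa(t_0)\bar q)$ is $(\kappa(t)-\kappa(t_0))D^2\bar q\,e$. As $\bar v$ lies above its tangent plane at $z(s(t_0))$, we get
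$$\int_{t_0}^t\big(\kappa(r)-\kappa(t_0)\big)\,D^2\bar q(s(r))\,e(r)\cdot\big(s(t)-s(r)\big)\,dr\ge0$$
for $t$ on both sides of $t_0$. Suppose $D^2\bar q\,e\cdot e>0$ at some point. Nearby, the inequality says that $\kappa(t_0)$ is at most a positively weighted average of $\kappa$ over any interval with endpoint $t_0$. Taking $t_0$ to be a maximum point of $\kappa$ on a compact interval, we see that $\kappa$ is constant along characteristics. Then so is $x$, since $\mathcal Ae=0$, and this contradicts Step 2. If $D^2\bar q\,e\cdot e<0$ we use a minimum point instead.

Thus $p''+2b\cdot\omega\equiv0$. If $b=0$, then $N$ is flat and $\nabla\varphi$ is constant along characteristics. So $\bar v$ agrees with one supporting plane along each of them, and again $x$ is constant. Hence $b\neq0$.

\textit{Step 4: The supporting plane at a point of $N$ touches only at that point.}
By (1), $\varphi=\frac12B_0\zeta\cdot\zeta+\beta(t)\cdot\zeta+\varphi_0(t)$ with $B_0>0$ constant. We have
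$$B_0\omega=\kappa b-\beta',\qquad\beta''\cdot\zeta+\varphi_0''=\kappa p''+B_0\omega\cdot\omega,\qquad p''+2b\cdot\omega=0.$$
The first and third equations show that $\kappa$ and $\omega$ depend only on $t$, and then the second gives $\beta''=0$. So $\kappa$, $\omega$ and $\varphi$ are smooth, and $\omega'=\kappa'B_0^{-1}b$. Along characteristics $x'=\kappa'\nu$. By Step 2 we may shrink $N$ so that $\kappa'\ne0$.

Suppose the supporting plane at $z(s_0)$ also touches at $z(s_0)+w$. By monotonicity,
\begin{equation}\label{mono}
w\cdot\big(x(s)-x(s_0)\big)\le\big(x(s)-x(s_0)\big)\cdot\big(z(s)-z(s_0)\big).
\end{equation}
The right side is $O(|s-s_0|^2)$, so $w$ is orthogonal to $Dx(s_0)\xi=(\mathcal A\xi,0)+(\nabla\kappa\cdot\xi)\nu$ for all $\xi$. Taking $\xi=e$ shows that $w$ is tangent to $N$. The other directions then show that $w=a\,z'(t_0)$ for some $a\in\R$, where $z(t)$ is the characteristic through $z(s_0)$. Along this curve,
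$$\nu(t)\cdot z'(r)=\int_r^tb\cdot\big(\omega(\tau)-\omega(r)\big)\,d\tau=\tfrac12\kappa'(r)\,(B_0^{-1}b\cdot b)\,(t-r)^2+O(|t-r|^3).$$
Therefore the right side of \eqref{mono} is $O(|t-t_0|^4)$ along the curve, while the left side equals
$$\tfrac a6\,\kappa'(t_0)^2\,(B_0^{-1}b\cdot b)\,(t-t_0)^3+O(|t-t_0|^4).$$
Hence $a=0$.

\textit{Step 5: Conclusion.}
Take a point close to some $z\in N$, on the side where the \MA measure vanishes, and a supporting plane there. By Step 4 and the differentiability at $z$, its contact set lies in a small neighborhood of $z$ and does not meet $N$. Being convex, it is a compact subset of that side. Then the subgradient image of any neighborhood of the contact set contains a ball, which contradicts (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\HH(\Sigma\setminus J)>0$, then Proposition \ref{setup} applies, and Lemma \ref{blow} contradicts Lemma \ref{rigid}. So $\HH(\Sigma\setminus J)=0$. Rectifiability follows since $J$ is covered by countably many Lipschitz hypersurfaces \cite{Z}.

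In $U_1\setminus\Sigma$ the potential is locally a strictly convex Alexandrov solution with continuous positive right-hand side, hence $u\in W^{2,p}_{loc}$ there for all $p<\infty$ by \cite{C1}. The singular part of $DT$ is thus concentrated on $\Sigma$. The Cantor part of the derivative of a $BV$ map vanishes on sets that are $\sigma$-finite for $\HH$, see \cite[Proposition 3.92]{AFP}. Therefore $T\in SBV_{loc}(U_1)$.
\end{proof}

\end{document}
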